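# Adaptive virtual elements converge at the optimal rate on general polytopal meshes, for every stabilization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the standard adaptive virtual element method (VEM) for the Laplace eigenvalue problem and the Poisson problem converges linearly and at the optimal rate. The result holds on general shape-regular polygonal and polyhedral meshes, for every polynomial degree, every admissible stabilization and every bulk parameter θ∈(0,1). The rate is optimal among all shape-regular polytopal meshes, not only those that the refinement rule can produce. The proof also covers the symmetric interior penalty method with any coercive penalty, and a hybrid high-order method.

## 1. Introduction

Gardini and Vacca [21] proved the eigenvalue bound $|\lambda-\lambda_h|\lesssim h^{2\min(k,r)}$ for the VEM of degree $k$ when the eigenfunctions lie in $H^{1+r}$. On nonconvex domains $r<1$ in general, so the full order requires local refinement. They named the convergence of adaptive VEM for eigenvalue problems as future work.

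**Best previous results.**

- Cangiani, Georgoulis, Pryer and Sutton [11] proved upper and lower a posteriori bounds for source problems on general polytopal meshes.
- Beirão da Veiga, Canuto, Nochetto, Vacca and Verani proved contraction [3] and optimality [4] for source problems. They assume $k=1$, two-dimensional *triangular* meshes with hanging nodes, and a *sufficiently large* stabilization parameter. They write that "general polygonal elements are currently out of reach" [3]. Canuto and Fassino [12] extended the contraction to higher degree on such meshes.
- For the interior penalty method, optimality is known for sufficiently large penalty [9]. For a merely coercive penalty, convergence is known without a rate [24], and contraction is known for weakly penalized lowest-order variants [22].
- For conforming finite elements, optimality is well understood [7, 13], including eigenvalue problems [8, 16]. Diening and Storn [17] recently removed the smallness condition on θ for conforming Lagrange elements.

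**What is new.** Theorem 1 removes the restrictions on element shape, dimension, degree and stabilization, and it covers multiple eigenvalues. To my knowledge it is the first convergence rate for the adaptive VEM loop on general polytopal meshes, and the first for adaptive VEM eigenvalue computations on any meshes.

There are two obstacles. The spaces are not nested, so the quasi-orthogonality results of [20] do not apply directly. Also, the stabilization term in the estimator has no factor $h$ that shrinks under refinement. We use neither quasi-orthogonality nor estimator reduction. They are replaced by two statements.

- Along any long enough sequence of refinements, at some step the refined elements carry a negligible part of the initial error (Proposition 7).
- If the best approximation error is concentrated on few elements, then so is the estimator (Proposition 8).

## 2. Setting and main results

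Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded Lipschitz polytope, and fix $k\ge1$. Let $H=H^1_0(\Omega)$ with inner product $a(v,w)=(\nabla v,\nabla w)$. Unmarked norms are $L^2$ norms.

**Meshes.** A mesh $T$ is a finite cell complex of closed polytopes with union $\overline\Omega$. Hanging nodes count as vertices, and for $d=2$ "face" means edge. Let $h_K=\operatorname{diam}K$ and $h_T=\max_K h_K$. The mesh is *γ-regular* if, for every element $K$:

- $K$ is star-shaped with respect to a ball of radius $\gamma h_K$;
- for $d=3$, each face of $K$ is star-shaped with respect to a disc of radius $\gamma h_K$;
- each edge of $K$ has length at least $\gamma h_K$.

Up to the value of γ, these are the assumptions of [21].

Suppose every element of $T'$ lies in an element of $T$. An element of $T$ is *split* if, as a set, it is not an element of $T'$. We say that $T'$ *refines* $T$ if, in addition, every element that touches no split element keeps its faces, edges and vertices.

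For $M\subset T$, let $\mathcal NM$ be the set of elements touching an element of $M$, and let $\mathcal N^r$ be the $r$-th iterate. For any elementwise quantity $x(K)$ we write $x(M)^2=\sum_{K\in M}x(K)^2$.

Let $\mathbb P_k(T)$ be the discontinuous piecewise polynomials, on which derivatives act elementwise. Let $\Pi^0$ be the $L^2$ projection onto $\mathbb P_k(T)$, and Π the elementwise elliptic projection that preserves element means. Put
$$\delta(v;K)=\|\nabla(v-\Pi v)\|_K=\min_{p\in\mathbb P_k}\|\nabla(v-p)\|_K .$$

**The method.** Let $V_T\subset H$ be the enhanced virtual element space of degree $k$ [1, 21], with local spaces $V(K)$. Set
$$a_T(v,w)=\sum_{K}\big[(\nabla\Pi v,\nabla\Pi w)_K+s_K(v,w)\big].$$
Here $s_K$ is any symmetric bilinear form on $V(K)$, determined by the polytope $K$, such that
$$c_0\,\delta(v;K)^2\le s_K(v,v)\le c_1\,\delta(v;K)^2 .$$
The constants $0<c_0\le c_1$ are arbitrary. The usual indicator, with $[\cdot]$ denoting jumps, is
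$$\operatorname{res}(f,q;K)^2=h_K^2\|f+\Delta q\|_K^2+h_K\|[\partial_nq]\|_{\partial K\cap\Omega}^2,$$
$$\eta(f,v;K)^2=\operatorname{res}(f,\Pi v;K)^2+s_K(v,v).$$

**Problem (S).** Let $f\in L^2(\Omega)$, and let $u\in H$ solve $-\Delta u=f$. Define $u_T\in V_T$ by $a_T(u_T,v)=(\Pi^0f,v)$ for all $v\in V_T$. Put $\eta_T(K)=\eta(f,u_T;K)$ and $\mathrm{err}_T=\|\nabla(u-u_T)\|$. For any mesh $\mathcal P$, put
$$E(\mathcal P)^2=\sum_{P\in\mathcal P}\Big(\delta(u;P)^2+h_P^2\min_{q\in\mathbb P_k}\|f-q\|_{\mathcal NP}^2\Big).$$

**Problem (EV).** Let λ be a Dirichlet eigenvalue. Let $I$ be the set of its indices in the ordered spectrum, and $(u_j)_{j\in I}$ orthonormal eigenfunctions. Let
$$b_T(v,w)=(\Pi^0v,\Pi^0w)+\tilde s_T(v,w),\qquad 0\le\tilde s_T(v,v)\le c_2\|v-\Pi^0v\|^2,$$
with $\tilde s_T$ symmetric. This covers both mass forms of [21]. Let $(\lambda_{T,i},u_{T,i})$ be the ordered, $b_T$-orthonormal eigenpairs of $a_T$ relative to $b_T$. Put
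$$\eta_T(K)^2=\sum_{i\in I}\eta(\lambda_{T,i}\Pi^0u_{T,i},u_{T,i};K)^2,\qquad E(\mathcal P)^2=\sum_{j\in I}\delta(u_j;\mathcal P)^2,$$
$$\mathrm{err}_T=\max_{i\in I}|\lambda-\lambda_{T,i}|^{1/2}+\max_{j\in I}\operatorname{dist}_H\big(u_j,\operatorname{span}_{i\in I}u_{T,i}\big).$$

**The algorithm.** Fix θ∈(0,1). We abbreviate the subscript $T_\ell$ to $\ell$, and write $\eta_T=\eta_T(T)$. For $\ell=0,1,\dots$:

1. Solve the discrete problem on $T_\ell$.
2. Choose $M_\ell\subset T_\ell$ with $\eta_\ell(M_\ell)\ge\theta\eta_\ell$.
3. Let $T_{\ell+1}$ be any refinement of $T_\ell$ in which all elements of $M_\ell$ are split.

**Theorem 1.** *Suppose all $T_\ell$ are γ-regular. For (EV), suppose also that $h_{T_0}\le h_*$. The threshold $h_*>0$ and the constants in (a) depend only on $\Omega,k,\gamma,\theta,c_0,c_1$ and, for (EV), on $c_2$ and λ.*

*(a) There are $C$ and $q<1$ such that, for all $\ell,n\ge0$,*
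$$\mathrm{err}_\ell\le C\eta_\ell,\qquad \eta_{\ell+n}\le Cq^n\eta_\ell .$$

*(b) Suppose in addition that $\#M_\ell$ is minimal up to a fixed factor, and that*
$$\#T_\ell-\#T_0\le C_{\rm cl}\sum_{j<\ell}\#M_j. \tag{1}$$
*For $s>0$ and $0<\gamma'\le\gamma$, put*
$$A_s=\sup_{N\ge\#T_0}N^s\inf\{E(\mathcal P):\ \mathcal P\text{ any }\gamma'\text{-regular mesh},\ \#\mathcal P\le N\}.$$
*Then, for all $\ell$,*
$$\eta_\ell\le C'\big(A_s+(\#T_0)^s\eta_0\big)(\#T_\ell)^{-s}.$$
*The constant $C'$ depends also on $s,\gamma',C_{\rm cl}$ and the marking factor.*

The meshes $\mathcal P$ need not be related to $T_0$ or to the refinement rule. Section 8 gives, for every regular initial mesh, a rule that preserves regularity and satisfies (1).

**Corollary 2.** *For (EV) with $d=2$, under the assumptions of Theorem 1(b), $|\lambda-\lambda_{\ell,i}|\le C(\#T_\ell)^{-k}$ for all $i\in I$, whatever the angles of Ω.*

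Section 9 proves both results for the interior penalty and hybrid high-order methods.

**Scope.** We treat the Laplacian and exclude arbitrarily small edges, as does the analysis in [21]. The estimator contains the stabilization term; we do not claim the stabilization-free bounds of [3]. The value of $q$ produced by the proof is very close to 1.

## 3. Structure of the method

Constants in $\lesssim$ and $\approx$ are independent of the meshes and of $f$.

### 3.1 Standard facts

Choose the centres of the balls and discs by a fixed rule. Joining them to the edges gives a conforming, shape-regular simplicial *submesh*. Each $K$ contains boundedly many simplices, all of diameter $\approx h_K$.

Since Ω is Lipschitz, the elements containing a given vertex or edge are linked through faces containing it. Hence touching elements have comparable diameters, and $\#\mathcal N^rK\lesssim1$ for fixed $r$. Inverse, trace and Poincaré inequalities hold uniformly, the last also on the patches $\mathcal N^rK$.

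A continuous piecewise affine function on the submesh whose nodal values are local element diameters has bounded gradient. It is therefore Lipschitz on Ω, which gives
$$h_K\lesssim h_L+\operatorname{dist}(K,L)\qquad(K,L\in T). \tag{2}$$

We use a strong and a weak local norm, with traces taken from inside $K$:
$$\|w\|_{1,K}^2=h_K^{-2}\|w\|_K^2+\|\nabla w\|_K^2,\qquad \|w\|_{*,K}^2=h_K^{-2}\|w\|_K^2+h_K^{-1}\|w\|_{\partial K}^2 .$$
They satisfy
$$\|w\|_{*,K}\lesssim\|w\|_{1,K},\qquad \|w-\Pi w\|_{1,K}\lesssim\delta(w;K),\qquad \|\nabla\Pi w\|_K\lesssim\|w\|_{*,K}. \tag{3}$$
The last bound follows by integrating $(\nabla w,\nabla\Pi w)_K$ by parts.

Subtracting the mean of the gradient and using the Slobodeckij seminorm gives
$$\delta(w;K)\lesssim h_K^{1/4}|\nabla(w-p)|_{H^{1/4}(K)}\qquad(p\in\mathbb P_k). \tag{4}$$
Finally, we use the shift theorem on Lipschitz domains [23]:
$$\|w\|_{H^{5/4}(\Omega)}\lesssim\|\Delta w\|_{H^{-3/4}(\Omega)}\qquad(w\in H). \tag{5}$$

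### 3.2 Four properties

The proof uses only the following properties of the method.

- **(H1)** There is a linear projection $J=J_T$ of $H$ onto $V_T$ with $\|Jv-q\|_{1,K}\lesssim\|v-q\|_{*,\mathcal NK}$ for all $v\in H$ and $q\in\mathbb P_k(T)$.
- **(H2)** On $V_T$, the form $a_T$ is symmetric and $a_T(v,v)\gtrsim\|\nabla v\|^2$. Moreover $a_T=a+\sum_Kc_K$, with bilinear forms satisfying $|c_K(v,w)|\lesssim\delta(v;\mathcal NK)\,\delta(w;\mathcal NK)$.
- **(H3)** $(Jv)|_K$ and $c_K(v,w)$ are determined by the polytopes in $\mathcal NK$ and the restrictions of $v,w$ to them.
- **(H4)** Put $\xi(f,v;K)^2=\operatorname{res}(f,\Pi v;K)^2+\delta(v;K)^2$. For $f\in L^2$ and $v\in V_T$, we have $\eta(f,v;K)\lesssim\xi(f,v;\mathcal N^2K)$ and $\xi(f,v;K)\lesssim\eta(f,v;\mathcal N^2K)$.

**Lemma 3.** *The VEM satisfies (H1)–(H4).*

*Proof.* (H2) and (H4) are immediate, with $c_K(v,w)=s_K(v,w)-(\nabla(v-\Pi v),\nabla(w-\Pi w))_K$.

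The degrees of freedom χ are vertex values and scaled moments on edges, faces and elements. Let $|v|_\chi$ be their Euclidean norm. After scaling to $h_K=1$,
$$|v|_\chi\approx\|v\|_K\approx\|v\|_{1,K}\qquad(v\in V(K)). \tag{6}$$
See [14] for $d=2$. For completeness, here is an induction on the dimension, starting from polynomials on edges. The statement on faces gives
$$\|v\|_{H^1(\partial K)}\lesssim|v|_\chi\lesssim\|v\|_{*,K}.$$
Integration by parts and the enhancement constraint give $\|\Pi^0v\|_K\lesssim|v|_\chi$. Since $\Delta v\in\mathbb P_k$, the function $v$ minimizes the Dirichlet energy among functions with the same trace and the same $\Pi^0v$. A radial extension of the trace, corrected by bubbles, therefore shows $\|v\|_{1,K}\lesssim|v|_\chi$. The multiplicative trace inequality now gives $|v|_\chi\lesssim\|v\|_K+\|v\|_K^{1/2}|v|_\chi^{1/2}$, and (6) follows.

Let $Q_L$ be the $L^2(L)$ projection onto $V(L)$. Let χ belong to the vertex, edge, face or element $X$. Set $\chi(Jv)=0$ if $X\subset\partial\Omega$. Otherwise let $\chi(Jv)$ be the average of $\chi(Q_Lv)$ over the elements $L\supset X$. Then $J$ is a projection onto $V_T$, and (H3) holds.

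Write $q_L=q|_L$. By (6),
$$|\chi(Q_Lv)-\chi(q_L)|\lesssim h_L^{1-d/2}\|v-q\|_{*,L}.$$
If $L$ and $L'$ share a face $F\supset X$, then $v$ has a single trace on $F$, so
$$|\chi(q_L-q_{L'})|\lesssim h_L^{(1-d)/2}\|q_L-q_{L'}\|_F\lesssim h_L^{1-d/2}\|v-q\|_{*,\{L,L'\}}.$$
On a boundary face the same argument bounds $\chi(q_L)$. Chaining through faces gives $|\chi(Jv-q_K)|\lesssim h_K^{1-d/2}\|v-q\|_{*,\mathcal NK}$ for every χ of $K$. Now (6) gives (H1). ∎

Taking $q=\Pi v$ in (H1) gives
$$\|v-Jv\|_{1,K}\lesssim\delta(v;\mathcal NK). \tag{7}$$
In particular, $J$ is bounded on $H$.

### 3.3 The residual

Through Section 6 we consider the source problem. We allow $f$ to have finitely many components, each treated separately, with squared quantities summed. Put
$$e(K)^2=\delta(u;K)^2+h_K^2\|f-\Pi^0f\|_K^2,\qquad \xi_T(K)=\xi(f,u_T;K),\qquad \xi_T=\xi_T(T).$$
If $T'$ refines $T$, then $e(T')\le e(T)$.

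The quantity $\xi(\cdot,\cdot;K)$ is a seminorm on $L^2\times H$. The standard bubble function estimate on the submesh [26] and inverse inequalities give, respectively,
$$\xi(f,u;K)\lesssim e(\mathcal NK),\qquad \xi(0,v;K)\lesssim\min_{p\in\mathbb P_1}\|\nabla(v-p)\|_{\mathcal NK}. \tag{8}$$
Write $J(u+y)=u+(Ju-u)+Jy$. By (7), (8) and (H1), for every $y\in H$,
$$\xi(f,J(u+y);K)\lesssim e(\mathcal N^2K)+\min_{p\in\mathbb P_1}\|y-p\|_{*,\mathcal N^2K}. \tag{9}$$

For $q\in\mathbb P_k(T)$ and $\varphi\in H$, define
$$R_K(f,q;\varphi)=(f+\Delta q,\varphi)_K-\tfrac12([\partial_nq],\varphi)_{\partial K\cap\Omega}.$$
These terms sum to $(f,\varphi)-(\nabla q,\nabla\varphi)$, and $|R_K(f,q;\varphi)|\le\operatorname{res}(f,q;K)\|\varphi\|_{*,K}$. Hence, for $v\in V_T$ and $w\in H$,
$$a_T(u_T-v,Jw)=(\nabla u-\nabla\Pi v,\nabla w)+\sum_Kr_K(v,w), \tag{10}$$
where
$$r_K(v,w)=-R_K(f,\Pi v;w-Jw)+(\Pi^0f-f,Jw)_K-(\nabla(v-\Pi v),\nabla Jw)_K-c_K(v,Jw).$$
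In the second and third terms we may subtract any polynomial of degree $k$ from $Jw$. So (H1) and (H2) give
$$|r_K(v,w)|\lesssim\xi(f,v;\mathcal NK)\min_{q\in\mathbb P_k(T)}\|w-q\|_{*,\mathcal N^2K}. \tag{11}$$

**Lemma 4.** *We have $\xi_T\approx e(T)$ and*
$$\|\nabla(u-u_T)\|+\|\nabla(u_T-Ju)\|+h_T^{-1/4}\|u-u_T\|\lesssim\xi_T .$$

*Proof.* Take $q=\Pi w$ in (11), and use $|(\nabla(v-\Pi v),\nabla w)_K|\le\delta(v;K)\delta(w;K)$. Then (10) gives
$$|a_T(u_T-v,Jw)-a(u-v,w)|\lesssim\xi(f,v;T)\,\delta(w;T).$$

The choice $v=u_T$, $w=u-u_T$ gives $\|\nabla(u-u_T)\|\lesssim\xi_T$, and hence $e(T)\lesssim\xi_T$. The choice $v=u_T$, $-\Delta w=u-u_T$ gives the $L^2$ bound, by (4) and (5).

The choice $v=Ju$, $w=u_T-Ju$ gives $\|\nabla(u_T-Ju)\|\lesssim e(T)$, by (7) and (9). Then (8) and (9) give $\xi_T\lesssim e(T)$. ∎

For $y,w\in H$, define
$$D_T(y)=u_T-J(u+y),\qquad \beta_K(w)=\min_{p\in\mathbb P_1}\|w-p\|_{*,\mathcal N^3K},\qquad \kappa_K(y)^2=e(\mathcal N^3K)^2+\beta_K(y)^2 .$$

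**Lemma 5.** *There are local terms $t_K$ with $|t_K(y,w)|\lesssim\kappa_K(y)\beta_K(w)$ such that*
$$a_T(D_T(y),Jw)=(\nabla u-\nabla\Pi(u+y),\nabla w)+\sum_Kt_K(y,w). \tag{12}$$
*A refinement that splits no element of $\mathcal N^3K$ leaves $t_K$, $\beta_K$ and $\kappa_K$ unchanged. Moreover,*
$$\xi_T(K)\lesssim\kappa_K(y)+\|\nabla D_T(y)\|_{\mathcal NK}. \tag{13}$$

*Proof.* Put $x=u+y$ and apply (10) with $v=Jx$. We have
$$(\nabla\Pi(x-Jx),\nabla w)=(\nabla(x-Jx),\nabla\Pi w)=-\sum_KR_K(0,\Pi w;x-Jx).$$
So (12) holds with $t_K(y,w)=r_K(Jx,w)-R_K(0,\Pi w;x-Jx)$.

The first term is bounded by (9) and (11). For the second, (7) and (H1) give $\|x-Jx\|_{*,K}\lesssim\kappa_K(y)$. Also $\operatorname{res}(0,\Pi w;K)$ is unchanged when an affine function is subtracted from $w$, so it is $\lesssim\beta_K(w)$ by (3).

By (H3), $t_K$ depends only on the polytopes in $\mathcal N^2K$. These do not change if no element of $\mathcal N^3K$ is split. Finally, (13) follows from (8) and (9). ∎

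## 4. Sums over the whole refinement history

Let $T_0,\dots,T_N$ be any γ-regular meshes, each refining the previous one. Let $S_\ell\subset T_\ell$ be the set of elements split at step $\ell$.

Consider the pairs $(\ell,K)$ with $K\in T_\ell$. Identify $(\ell,K)$ with $(\ell+1,K)$ whenever $K\notin\mathcal N^3S_\ell$. We call the resulting classes *states*. Each state $z$ is alive during an interval of steps. By Lemma 5, $t_z$, $\beta_z$ and $\kappa_z$ are well defined.

**Lemma 6.** *With a constant independent of $N$,*
$$\sum_z\kappa_z(y)^2\lesssim e(T_0)^2+\|\nabla y\|^2\qquad(y\in H).$$

*Proof.* **Step 1: packing.** Let $\mathcal K$ be the collection of all elements of all the meshes, regarded as sets. Let $\mathcal K_i$ consist of those with $2^{-i-1}<h_K\le2^{-i}$.

Suppose $K'\subsetneq K$ both lie in $\mathcal K$. In the mesh containing $K'$, some other element inside $K$ touches $K'$, and it has comparable volume. Thus $|K'|\le c|K|$ with a fixed $c<1$. It follows that each $\mathcal K_i$ has bounded overlap. So a ball of radius $\approx2^{-i}$ meets boundedly many members of $\mathcal K_i$.

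A state of $K$ ends before step $N$ only when an element of size $\approx h_K$ within distance $\lesssim h_K$ is split. Hence each $K$ has boundedly many states, and each $L\in\mathcal K$ lies in the patches of boundedly many states. It remains to prove
$$\sum_z\beta_z(y)^2\lesssim\|\nabla y\|^2,\qquad \sum_{L\in\mathcal K}e(L)^2\lesssim e(T_0)^2. \tag{14}$$

**Step 2: the first sum.** This is a square function estimate of Dorronsoro type [18]. Extend $y$ by zero. Write $y=\sum_{j\in\mathbb Z}y_j$, where $\hat y_j$ is the restriction of $\hat y$ to frequencies of modulus in $[2^j,2^{j+1})$.

Let $Z_i$ be the set of states of elements of $\mathcal K_i$. Their patches lie in balls $B_z$ of radius $\approx2^{-i}$ with bounded overlap. The Bramble–Hilbert lemma gives
$$\beta_z(y_j)^2\lesssim4^{-i}\|D^2y_j\|_{B_z}^2.$$
The choice $p=0$ and the multiplicative trace inequality give
$$\beta_z(y_j)^2\lesssim4^i\|y_j\|_{B_z}^2+2^i\|y_j\|_{B_z}\|\nabla y_j\|_{B_z}.$$
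Using the first bound for $j\le i$ and the second for $j>i$, we get
$$\sum_{z\in Z_i}\beta_z(y_j)^2\lesssim2^{-|i-j|}\|\nabla y_j\|_{\mathbb R^d}^2.$$
Each $\beta_z$ is a continuous seminorm on $H^1(\mathbb R^d)$. Minkowski's inequality and Young's convolution inequality now give the first bound in (14).

**Step 3: local regularity.** All notation in this step refers to $T_0$. We claim that for $K\in T_0$,
$$h_K^{1/4}|\nabla(u-\Pi u)|_{H^{1/4}(K)}\lesssim e(\mathcal N^2K). \tag{15}$$

Let $v\in H$ be the degree $k$ Lagrange function on the submesh obtained by nodal averaging of $\Pi u$, with zero boundary values. The chaining argument of Lemma 3 gives $\|v-\Pi u\|_{1,L}\lesssim\delta(u;\mathcal NL)$. The same bound then holds for $w=u-v$.

A polynomial on a simplex, extended by zero, belongs to $H^{1/4}(\mathbb R^d)$. By scaling, $v-\Pi u$ satisfies (15) in place of $u-\Pi u$. It remains to treat $w$.

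Let φ be piecewise affine on the submesh, equal to 1 at the vertices in $K$ and 0 at the others. For $\psi\in C_c^\infty(\Omega)$,
$$a(\varphi w,\psi)=a(w,\varphi\psi)-2(\nabla w\cdot\nabla\varphi,\psi)+\sum_\tau(w\,\partial_n\varphi,\psi)_{\partial\tau},$$
where τ runs over the boundedly many simplices in the support of φ.

Express $a(w,\varphi\psi)$ through the residuals $f+\Delta v$ and $[\partial_nv]$ on the submesh, and bound these by the bubble function estimate. Together with the bound on $w$, this gives
$$|a(\varphi w,\psi)|\lesssim e(\mathcal N^2K)\sum_\tau\|\psi\|_{*,\tau}.$$
The Hölder and Sobolev inequalities give $\|\psi\|_\tau\lesssim h_K^{3/4}\|\psi\|_{H^{3/4}(\Omega)}$. The scaled trace theorem gives $\|\psi\|_{\partial\tau}\lesssim h_K^{-1/2}\|\psi\|_\tau+h_K^{1/4}|\psi|_{H^{3/4}(\tau)}$. Therefore
$$\|\Delta(\varphi w)\|_{H^{-3/4}(\Omega)}\lesssim h_K^{-1/4}e(\mathcal N^2K).$$
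Since $\varphi=1$ on $K$, (5) proves (15).

**Step 4: the second sum.** Let $L\in\mathcal K$ with $L\subset K\in T_0$, and let Π and $\Pi^0$ still refer to $T_0$. By (4),
$$e(L)^2\lesssim h_L^{1/2}|\nabla(u-\Pi u)|_{H^{1/4}(L)}^2+h_L^2\|f-\Pi^0f\|_L^2 .$$
Sum over the $L\subset K$ in $\mathcal K_i$ using bounded overlap, and then sum the geometric series in $i$. By (15) the result is $\lesssim e(\mathcal N^2K)^2$. Summing over $K\in T_0$ finishes the proof. ∎

## 5. The refined elements cannot always carry the error

**Proposition 7.** *For every $\varepsilon>0$ there is $N=N(\varepsilon)$ such that every sequence $T_0,\dots,T_N$ as in Section 4 satisfies*
$$\min_{0\le\ell<N}\xi_\ell(\mathcal N^3S_\ell)\le\varepsilon\,e(T_0).$$

The idea is to run a single iterative solver in $H$ for all the discrete problems at once. Before each iteration we pass to a subinterval of steps on which the current residual barely depends on $\ell$. The solver is Richardson's iteration with the fictitious space preconditioner [25].

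*Proof.* Write $e_0=e(T_0)$. Equip $V_\ell$ with the inner product $a_\ell$ and its norm $\|\cdot\|_\ell\approx\|\nabla\cdot\|$. Let $J_\ell^*:V_\ell\to H$ be the adjoint of $J_\ell$, and put
$$\rho_\ell(y)=J_\ell^*D_\ell(y).$$
Then $a(\rho_\ell(y),w)$ is the left side of (12).

**Step 1: variation of the residual.** Let $P_\ell$ be the $L^2$-orthogonal projection onto $\nabla\mathbb P_k(T_\ell)$, so that $\nabla\Pi_\ell=P_\ell\nabla$. The ranges of these projections increase with $\ell$.

Let $\mathcal C_i$ be the set of states alive at exactly one of the steps $i$ and $i+1$. Put
$$\omega_i(y)=\|(P_{i+1}-P_i)\nabla(u+y)\|^2+\sum_{z\in\mathcal C_i}\kappa_z(y)^2 .$$
By orthogonality, the first terms sum to at most $\|(1-P_0)\nabla(u+y)\|^2$. Each state lies in at most two of the sets $\mathcal C_i$. So Lemma 6 gives
$$\sum_{i<N}\omega_i(y)\lesssim e_0^2+\|\nabla y\|^2. \tag{16}$$

Subtract the identities (12) at two steps $\ell<m$. The states alive at both steps cancel, and every remaining state lies in some $\mathcal C_i$ with $\ell\le i<m$. The Cauchy–Schwarz inequality and (14), applied to $w$, yield
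$$\|\nabla(\rho_m(y)-\rho_\ell(y))\|^2\lesssim\sum_{i=\ell}^{m-1}\omega_i(y). \tag{17}$$

**Step 2: a uniform contraction.** The operators $J_\ell$ are uniformly bounded. For $v\in V_\ell$,
$$\|v\|_\ell^2=a_\ell(v,J_\ell v)=a(J_\ell^*v,v)\lesssim\|\nabla J_\ell^*v\|\,\|v\|_\ell .$$
So the spectrum of $J_\ell J_\ell^*$ lies in a fixed compact subset of $(0,\infty)$. Fix $\tau>0$ and $q_0<1$ with $\|1-\tau J_\ell J_\ell^*\|\le q_0$ for all $\ell$. Put $q_1=(1+q_0)/2$.

**Step 3: iteration.** Let $n_j=\lceil C_2q_1^{-2j}\rceil$, with $C_2\ge1$ chosen below. Let $N=n_0n_1\cdots n_r$, with $r$ chosen at the end. We construct intervals $I_0\supset I_1\supset\cdots$ with $\#I_j=n_j\cdots n_r$, and functions $y_j\in H$, such that
$$\max_{\ell\in I_j}\|D_\ell(y_j)\|_\ell\le C_0q_1^je_0,\qquad \|\nabla y_j\|\le C_1(1-q_1^j)e_0. \tag{18}$$

Start with $I_0=\{0,\dots,N-1\}$ and $y_0=0$. Lemma 4 and $e(T_\ell)\le e_0$ provide $C_0$. Put $C_1=\tau C_JC_0/(1-q_1)$, where $C_J$ bounds the norms of the $J_\ell$.

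Given $I_j$ and $y_j$, divide $I_j$ into $n_j$ consecutive blocks of equal length. By (16), one block $I_{j+1}$ satisfies
$$\sum_{i\in I_{j+1}}\omega_i(y_j)\le Ce_0^2/n_j, \tag{19}$$
where $C$ does not depend on $C_2$.

Pick $m\in I_{j+1}$ and put $y_{j+1}=y_j+\tau\rho_m(y_j)$. The second bound in (18) persists by the choice of $C_1$. For every $\ell\in I_{j+1}$,
$$D_\ell(y_{j+1})=(1-\tau J_\ell J_\ell^*)D_\ell(y_j)+\tau J_\ell\big(\rho_\ell(y_j)-\rho_m(y_j)\big).$$
By (17) and (19), its norm is at most $(q_0C_0+C'C_2^{-1/2})q_1^je_0$. Choose $C_2$ so that $C'C_2^{-1/2}\le(q_1-q_0)C_0$. This closes the induction.

**Step 4: conclusion.** The interval $I_{r+1}$ consists of a single index $\ell$. The states at step $\ell$ of all elements of $\mathcal N^3S_\ell$ belong to $\mathcal C_\ell$. By (13), (18) and (19),
$$\xi_\ell(\mathcal N^3S_\ell)\lesssim\omega_\ell(y_r)^{1/2}+\|D_\ell(y_r)\|_\ell\lesssim q_1^re_0 .$$
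The constant is independent of $r$, so it suffices to take $r$ large. ∎

## 6. Few elements carry almost all of the estimator

**Proposition 8.** *For every $\varepsilon>0$ there are $\nu>0$ and $C_\varepsilon$ with the following property. If $M\subset T$ and $e(T\setminus M)\le\nu\,e(T)$, then some $M'\subset T$ satisfies*
$$\#M'\le C_\varepsilon\#M,\qquad \xi_T(T\setminus M')\le\varepsilon\,\xi_T .$$

We cut off the discrete error in position and scale simultaneously. This uses the decay of interactions between scales, as in adaptive wavelet methods [15].

*Proof.* Write $e=e(T)$. We may assume $e>0$ and $\nu<1$, so $M\ne\emptyset$. Put
$$b_K(w)=\min_{p\in\mathbb P_1}\|\nabla(w-p)\|_{\mathcal N^3K}.$$
Then $\beta_K(w)+\delta(w;K)\lesssim b_K(w)$ and $\sum_Kb_K(w)^2\lesssim\|\nabla w\|^2$.

**Step 1: a multilevel expansion.** Fix a triangulation of Ω, independent of $T$, and its uniform dyadic refinements. Let $\phi_\alpha$ run over the interior hat functions of all levels $i\ge0$, normalized in $H$. Let $x_\alpha$ be the node of $\phi_\alpha$, and put $h_\alpha=2^{-i}$.

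Every $y\in H$ has an expansion $y=\sum c_\alpha\phi_\alpha$ with $\sum|c_\alpha|^2\lesssim\|\nabla y\|^2$; see [10]. Apply this to $y=u_T-Ju$. By Lemma 4, $\sum|c_\alpha|^2\lesssim e^2$.

For $j\ge i$, consider two matrices whose columns are indexed by the α of level $i$:

- $|a(\phi_{\alpha'},\phi_\alpha)|$, with α′ of level $j$;
- $b_K(\phi_\alpha)$, with $K\in T$ and $2^{-j-1}<h_K\le2^{-j}$.

Their entries are $\lesssim2^{-(j-i)d/2}$. An entry vanishes if $\phi_\alpha$ is affine on the support of $\phi_{\alpha'}$, or on the patch $\mathcal N^3K$, respectively. So each column has $\lesssim2^{(j-i)(d-1)}$ nonzero entries, and each row has $\lesssim1$. By Schur's test,
$$\text{both matrices have }\ell^2\text{ operator norm}\lesssim2^{-(j-i)/2}. \tag{20}$$
In particular, $\|\nabla\sum c'_\alpha\phi_\alpha\|^2\lesssim\sum|c'_\alpha|^2$ for any coefficients $c'_\alpha$.

**Step 2: distance in position and scale.** Give $\mathbb R^d\times(0,\infty)$ the hyperbolic metric
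$$\cosh\operatorname{dist}_{\mathbb H}\big((x,t),(x',t')\big)=1+\frac{|x-x'|^2+(t-t')^2}{2tt'}.$$
Place each element $K$ at $(x_K,h_K)$, for some $x_K\in K$. Place each α at $(x_\alpha,\bar h_\alpha)$, where $\bar h_\alpha=h_\alpha+h_L$ for an element $L\ni x_\alpha$. A hyperbolic ball of radius $R$ contains at most $C(R)$ elements of $T$.

If $\operatorname{supp}\phi_\alpha$ meets the patch $\mathcal N^3K$, then (2) gives $\bar h_\alpha\approx h_\alpha+h_K$. Also, if $|x-x'|\lesssim t+t'$, the hyperbolic distance is at most $C+|\log(t/t')|$. For large $R$ we conclude:

- If $b_K(\phi_\alpha)\ne0$ and α is at distance at least $R$ from $K$, then $h_\alpha\gtrsim\exp(R)\,h_K$.
- If $a(\phi_\alpha,\phi_{\alpha'})\ne0$ and α is at distance at least $R$ from α′, then $h_\alpha$ and $h_{\alpha'}$ differ by a factor $\gtrsim\exp(R)$. To see this, compare both heights using an element that meets both supports.

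By (20), the full matrices $(b_K(\phi_\alpha))$ and $(|a(\phi_{\alpha'},\phi_\alpha)|)$, restricted to pairs at distance at least $R$, have norm $\lesssim\exp(-R/2)$.

**Step 3: the cutoff.** Let $\varrho(\cdot)$ be the hyperbolic distance to $M$. Fix an integer $n\ge1$. For some $t\in\{0,2R,\dots,2(n-1)R\}$, the coefficients with $t\le\varrho(\alpha)<t+2R$ have squared sum $\lesssim e^2/n$.

Split $y=y^-+y^0+y^+$ according to whether $\varrho(\alpha)$ lies below, in, or above this range. Put
$$M'=\{K:\varrho(K)\le t+R\}.$$
Then $\#M'\le C(2nR)\,\#M$, and $M'\supset\mathcal N^3M$ for large $R$.

Let $\sigma=\exp(-R/2)+n^{-1/2}+\nu$, and let $\hat\kappa_K=e(\mathcal N^3K)+b_K(y^-)$. We have $\|\nabla y^\pm\|\lesssim e$ and $\|\nabla y^0\|\lesssim\sigma e$. Step 2 and the hypothesis give
$$|a(y^-,y^+)|\lesssim\sigma e^2,\qquad \sum_{K\notin M'}\hat\kappa_K^2+\sum_{K\in M'}b_K(y^+)^2\lesssim\sigma^2e^2. \tag{21}$$

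Since $Jy=y$, we have $D_T(y^-)=Jy^0+Jy^+$. Apply (12) to the pair $(y^-,y^+)$, and write
$$\nabla u-\nabla\Pi(u+y^-)=-\nabla y^-+\nabla(1-\Pi)(u+y^-).$$
This gives
$$|a_T(Jy^0+Jy^+,Jy^+)|\lesssim|a(y^-,y^+)|+\sum_K\hat\kappa_K\,b_K(y^+)\lesssim\sigma e^2,$$
where we split the sum into $M'$ and its complement and used (21).

Coercivity gives $\|\nabla Jy^+\|^2\lesssim\sigma e^2$. Now (13), applied to $y^-$, and (21) give $\xi_T(T\setminus M')\lesssim\sigma^{1/2}e\approx\sigma^{1/2}\xi_T$. Take $R$ and $n$ large and ν small. ∎

The next lemma produces the set $M$ from an unrelated mesh.

**Lemma 9.** *Let $f=\lambda u+f_0$ with a constant $\lambda\ge0$. Let $\mathcal P$ be any γ′-regular mesh, and put*
$$E(P)^2=\delta(u;P)^2+h_P^2\min_{q\in\mathbb P_k}\|f_0-q\|_{\mathcal NP}^2.$$
*Then some $M\subset T$ satisfies $\#M\lesssim\#\mathcal P$ and $e(T\setminus M)\lesssim E(\mathcal P)$. The constants depend also on γ′ and λ.*

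The choices $\lambda=0$ and $f_0=0$ give the quantities $E(\mathcal P)$ of (S) and (EV), respectively.

*Proof.* Let $M$ consist of the $K\in T$ that touch some $P\in\mathcal P$ with $h_P<h_K$. By star-shapedness, such a $K$ contains a ball of radius $\gamma h_P$ within distance $h_P$ of $P$. So each $P$ accounts for boundedly many $K$, and $\#M\lesssim\#\mathcal P$.

Let $p_P$ be the elliptic projection of $u$ on $P$, and let $g_P$ be the minimizer in $E(P)$. Regard both as polynomials on $\mathbb R^d$. Then $h_P\|f-\lambda p_P-g_P\|_P\lesssim E(P)$. The first bound in (8), applied on $\mathcal P$, gives
$$h_P\|(\Delta+\lambda)p_P+g_P\|_P+h_P^{1/2}\|[\partial_np]\|_{\partial P\cap\Omega}\lesssim E(\mathcal NP).$$

Let $P$ and $P'$ share a face $F$, and put $q=p_P-p_{P'}$. Since $P\in\mathcal NP'$, we have $h_P\|g_P-g_{P'}\|_P\lesssim E(\mathcal NP)$. Norms of polynomials on $P$ and $P'$ are comparable. Using also (3), we get
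$$h_P\|(\Delta+\lambda)q\|_P+h_P^{-1/2}\|q\|_F+h_P^{1/2}\|\partial_nq\|_F\lesssim E(\mathcal N^2P).$$

The left side is a norm on $\mathbb P_k$. Indeed, suppose $q\ne0$ and $q=\partial_nq=0$ on $F\subset\{x_d=0\}$. Then $q=x_d^m\,q_m(x')+O(x_d^{m+1})$ with $m\ge2$ and $q_m\ne0$. So $(\Delta+\lambda)q$ has the nonzero lowest term $m(m-1)x_d^{m-2}q_m$.

Scale to $h_P=1$, restrict to the ball in $P$ and the disc in $F$, and use compactness; the parameter $\lambda h_P^2$ is bounded. This shows that the norm dominates $\|q\|_{1,P}$ uniformly. Chaining through faces, for each fixed $r$ there is $r'$ such that
$$\|\nabla(u-p_P)\|_{\mathcal N^rP}+h_P\|f-\lambda p_P-g_P\|_{\mathcal N^rP}\lesssim E(\mathcal N^{r'}P). \tag{22}$$

Let $K\notin M$. Every $P$ touching $K$ has $h_P\ge h_K$, so there are boundedly many of them, by the ball argument above. Since $K$ is connected, it is covered by $\mathcal N^rP$ for one such $P$ and a fixed $r$. Assign $K$ to this $P$.

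The elements assigned to $P$ have disjoint interiors and diameters at most $h_P$. So the sum of their $e(K)^2$ is at most the square of the left side of (22). Summing over $P$ proves the lemma. ∎

## 7. Eigenvalues and the proof of Theorem 1

For (EV), let $e$ and $\xi_T$ refer to the vector source problem with $u=(u_j)_{j\in I}$ and $f=\lambda u$. Then $\xi_T\lesssim1$. Comparing with a source problem is a standard device for finite elements [8, 16].

**Lemma 10.** *For $h=h_T$ small enough, $\mathrm{err}_T\lesssim\xi_T$. Moreover, for all $M\subset T$,*
$$\eta_T(M)\le C_3\,\xi_T(\mathcal N^2M)+\varepsilon_0\xi_T,\qquad \xi_T(M)\le C_3\,\eta_T(\mathcal N^2M)+\varepsilon_0\xi_T, \tag{23}$$
*where $C_3$ is independent of $T$ and $\varepsilon_0\lesssim h^{1/4}$.*

For (S), the same conclusions hold on every mesh with $\varepsilon_0=0$, by Lemma 4 and (H4).

*Proof.* **Spectral gap.** Let $G$ and $G_T$ be the exact and discrete source solution operators. Lemma 4 gives $\|G-\Pi^0G_T\|_{L^2\to L^2}\lesssim h^{1/4}$.

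The operator $\Pi^0G_T$ is self-adjoint on $L^2$. When $\tilde s_T=0$, its nonzero eigenvalues are the $1/\lambda_{T,i}$. Adding $\tilde s_T$ changes the Rayleigh quotient $b_T/a_T$ by $O(h^2)$. By the min-max principle, $|1/\lambda_{T,i}-1/\lambda_i|\lesssim h^{1/4}$ for all $i$, where missing discrete eigenvalues count as ∞.

Hence, for small $h$, the $\lambda_{T,i}$ with $i\in I$ are finite, and $|1-\lambda/\lambda_{T,i}|\gtrsim1$ for $i\notin I$.

**Eigenfunctions.** Put $w_j=G_T(\lambda u_j)$. For $v\in V_T$, Lemma 4 gives
$$|(a_T-\lambda b_T)(w_j,v)|=\lambda\,|(u_j-w_j,\Pi^0v)-\tilde s_T(w_j,v)|\lesssim h^{1/4}\xi_T\|v\|.$$
Write $w_j=\sum_{i\in I}Q_{ij}u_{T,i}+z_j$, where $z_j$ is $a_T$-orthogonal, and hence $b_T$-orthogonal, to these $u_{T,i}$. The spectral gap gives $\|\nabla z_j\|\lesssim h^{1/4}\xi_T$.

Together with Lemma 4, this bounds the eigenfunction part of $\mathrm{err}_T$. Also $b_T(w_j,w_l)=\delta_{jl}+O(h^{1/4})$, so $Q^\top Q=\mathrm{Id}+O(h^{1/4})$.

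**Eigenvalues.** Fix $i\in I$. Combine the $u_j,w_j,z_j$ with the bounded coefficients $(Q^{-1})_{ji}$ to obtain $\bar u,\bar w,\bar z$ with $\bar w=u_{T,i}+\bar z$. Then
$$(a_T-\lambda b_T)(\bar w,\bar w)=\lambda_{T,i}-\lambda+O(\xi_T^2).$$
By (H2), the bound on $\tilde s_T$, and $-\Delta\bar u=\lambda\bar u$, the same number equals
$$\|\nabla(\bar u-\bar w)\|^2-\lambda\|\bar u-\bar w\|^2+O(\delta(\bar w;T)^2)=O(\xi_T^2).$$
Thus $|\lambda-\lambda_{T,i}|\lesssim\xi_T^2$.

**Indicators.** In $L^2\times V_T$ we have
$$(\lambda u_j,w_j)=\sum_{i\in I}Q_{ij}\,(\lambda_{T,i}\Pi^0u_{T,i},u_{T,i})+(g_j,z_j),$$
where
$$g_j=\lambda(u_j-\Pi^0w_j)+\lambda\Pi^0z_j+\sum_{i\in I}Q_{ij}(\lambda-\lambda_{T,i})\Pi^0u_{T,i}.$$
So $\|g_j\|\lesssim\xi_T$, and $\xi(g_j,z_j;T)\lesssim h\|g_j\|+\|\nabla z_j\|\lesssim h^{1/4}\xi_T$. Since $\xi(\cdot,\cdot;M)$ is a seminorm and $Q,Q^{-1}$ are bounded, (H4) gives (23). ∎

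**Proof of Theorem 1.** We may assume $C_3\ge1$. Choose $h_*$ so that Lemma 10 applies and
$$\varepsilon_0\le\frac{\min(\theta,\sqrt{1-\theta^2})}{4C_3}.$$
Then (23) gives $\xi_\ell\le2C_3\eta_\ell$. So $\eta_\ell\approx\xi_\ell\approx e(T_\ell)$, and $\mathrm{err}_\ell\lesssim\eta_\ell$.

(a) The marking condition and (23) give $\xi_j(\mathcal N^2M_j)\ge\theta\xi_j/(4C_3^2)$ for every $j$. Also $M_j\subset S_j$. Apply Proposition 7 to $T_\ell,\dots,T_{\ell+N}$. For some $j\in[\ell,\ell+N)$,
$$e(T_{\ell+N})\le e(T_j)\lesssim\theta^{-1}\xi_j(\mathcal N^3S_j)\le\theta^{-1}\varepsilon\,e(T_\ell).$$
For a fixed small ε this gives $e(T_{\ell+N})\le\frac12e(T_\ell)$ for all $\ell$. Since $e(T_\ell)$ is nonincreasing, (a) holds with $q=2^{-1/N}$.

(b) Put $A=A_s+(\#T_0)^s\eta_0$. We may assume $A<\infty$ and $\eta_\ell>0$. Take ν from Proposition 8 with $\varepsilon=\sqrt{1-\theta^2}/(4C_3^2)$.

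Fix $j\le\ell$. By (a), $\#T_0\lesssim(A/\eta_j)^{1/s}$. By the definition of $A_s$ and Lemma 9, there is $M\subset T_j$ with
$$\#M\lesssim(A/\eta_j)^{1/s},\qquad e(T_j\setminus M)\le\nu\,e(T_j).$$
Let $M'$ be given by Proposition 8. By (23),
$$\eta_j(T_j\setminus\mathcal N^2M')\le(C_3\varepsilon+\varepsilon_0)\xi_j\le\sqrt{1-\theta^2}\,\eta_j .$$
So $\mathcal N^2M'$ satisfies the marking condition, and minimality gives $\#M_j\lesssim(A/\eta_j)^{1/s}$. By (1) and (a),
$$\#T_\ell\lesssim\sum_{j\le\ell}(A/\eta_j)^{1/s}\lesssim(A/\eta_\ell)^{1/s}\sum_{n\ge0}q^{n/s}.$$
This proves (b). ∎

**Proof of Corollary 2.** Let $\mathcal K^m_b$ denote the Kondratiev spaces on the polygon. We use two results from [2], valid for small $b>0$.

- For $m\ge1$, the map $\Delta:\mathcal K^{m+1}_{1+b}\cap H\to\mathcal K^{m-1}_{b-1}$ is an isomorphism.
- On suitable uniformly shape-regular graded triangulations with $O(N)$ elements, functions in $\mathcal K^{k+1}_{1+b}$ have degree $k$ approximation error $O(N^{-k/2})$ in $H^1$.

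We have $u_j\in L^2\subset\mathcal K^0_{b-1}$. Bootstrapping $-\Delta u_j=\lambda u_j$ gives $u_j\in\mathcal K^{k+1}_{1+b}$. So $A_{k/2}<\infty$ for some γ′, and Theorem 1 gives the claim. ∎

## 8. A refinement rule for arbitrary initial meshes

Let $U_0=T_0,U_1,\dots$ be uniformly regular meshes. Assume that $U_{g+1}$ subdivides the complex $U_g$, splitting each element into children of comparable diameter. Assume also that the elements of $U_g$, called *generation* $g$, have diameter $\approx2^{-g}$. The constants in this last condition may depend on $T_0$; they affect only $C_{\rm cl}$.

Such hierarchies always exist.

- **For $d=2$**, join the average of the vertices of each strictly convex polygon to its edge midpoints, as in [5]. Other initial elements are first cut into triangles by joining the star centre to the vertices and edge midpoints. From generation 2 on, all elements are images of dyadic squares under finitely many nondegenerate bilinear maps.
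- **For $d=3$**, pass to the submesh and then use uniform tetrahedral refinement [6].

Octrees and regular agglomeration hierarchies with these properties also qualify.

Call a partition into elements of the hierarchy *graded* if touching elements differ by at most one generation. Regard it as a mesh by taking each interface from the finer side and keeping all vertices. The faces of an element of generation $g$ are then faces of $U_g$ or $U_{g+1}$, and its edges are unions of edges of $U_{g+1}$. So graded meshes are uniformly regular.

To refine, split the smallest set that contains $M_\ell$ and, with each of its members, all touching elements of lower generation. The result is graded and refines $T_\ell$.

**Lemma 11.** *This rule satisfies (1).*

*Proof.* We adapt the counting argument of [7]. Write $g(K)$ for the generation of $K$. Each split element $L$ is linked to a marked element $K$ by a chain of touching elements of strictly increasing generation. We call $K$ *responsible* for $L$. It satisfies $g(K)\ge g(L)$ and $\operatorname{dist}(K,L)\lesssim2^{-g(L)}$.

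Fix a split element $L$, and let $K_1$ be responsible for it. While $g(K_i)>g(L)$, let $K_{i+1}$ be responsible for the parent of $K_i$. Then $g(K_{i+1})\ge g(L)$ and $\operatorname{dist}(K_i,K_{i+1})\lesssim2^{-g(K_i)}$. Also, $K_{i+1}$ was marked at an earlier step than $K_i$. So the $K_i$ are distinct, and the sequence ends at generation $g(L)$.

Give $K_i$ the weight $2^{g(L)-g(K_i)}\le1$. The last weight is 1. Stop as soon as the weights sum to at least 1. Their sum is then at most 2, so all the $K_i$ used lie within distance $C2^{-g(L)}$ of $L$. Hence
$$1\le\sum_{\substack{K\text{ marked},\ g(K)\ge g(L)\\ \operatorname{dist}(K,L)\le C2^{-g(L)}}}2^{g(L)-g(K)} .$$
Sum over all $L$ split before step $\ell$. A given $K$ occurs for boundedly many $L$ of each generation, so its total weight is bounded. Each split creates boundedly many elements, and (1) follows. ∎

## 9. Interior penalty and hybrid high-order methods

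Let π be the facewise $L^2$ projection onto $\mathbb P_{k-1}$. Consider pairs $(p,\mu)$, where $p\in\mathbb P_k(T)$ and μ is facewise in $\mathbb P_{k-1}$ and zero on $\partial\Omega$. Braces denote averages, and $[p]=p$ on boundary faces. Fix $\sigma>0$.

**SIPG.** The unknown is $p$, and we set $\mu=\pi\{p\}$ on interior faces. The form is
$$(\nabla p,\nabla p')+\sum_F\Big(\sigma h_F^{-1}([p],[p'])_F-([p],\{\partial_np'\})_F-([p'],\{\partial_np\})_F\Big).$$
We assume only that it is uniformly coercive on the meshes $T_\ell$ with respect to $\|\nabla p\|^2+\sum_Fh_F^{-1}\|[p]\|_F^2$.

**Mixed-order HHO.** The unknown is $(p,\mu)$. The quadratic form is the broken Dirichlet energy of the usual degree $k$ potential reconstruction, plus $\sigma\sum_Kh_K^{-1}\|\pi p|_K-\mu\|_{\partial K}^2$. Here $\sigma>0$ is arbitrary.

In both cases the load is $(f,p')$ and the mass form is $(p,p')$. The squared indicator is $\operatorname{res}(f,p;K)^2+j(K)^2$, where
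$$j(K)^2=h_K^{-1}\big(\|[p]\|_{\partial K}^2+\|\pi p|_K-\mu\|_{\partial K}^2\big).$$

**Theorem 12.** *Theorem 1 and Corollary 2 hold for both methods, with errors measured in the broken $H^1$ seminorm.*

*Proof.* We use a moment-preserving conforming companion, as in [19]. Average $p$ at the Lagrange nodes of the submesh, with zero boundary values. Add face bubbles and then element bubbles to obtain $v=\mathcal R(p,\mu)\in H$ with $\pi v=\mu$ and $\Pi^0v=p$. This construction is linear and local, and scaling gives
$$\|v-p\|_{1,K}^2\lesssim h_K^{-1}\Big(\sum_{F\cap K\ne\emptyset}\|[p]\|_F^2+\|\pi p|_K-\mu\|_{\partial K}^2\Big). \tag{24}$$
Identify the discrete space with its image $V_T$ under $\mathcal R$. The load and mass forms become $(\Pi^0f,v')$ and $(\Pi^0v,\Pi^0v')$. It suffices to verify (H1)–(H4).

*(H1) and (H3).* For $w\in H$, put $Jw=\mathcal R(\Pi^0w,\mu)$. On interior faces take $\mu=\pi\{\Pi^0w\}$ for SIPG and $\mu=\pi w$ for HHO. This is a local projection onto $V_T$. Since $w$ has no jumps, (24) gives
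$$\|Jw-\Pi^0w\|_{1,K}\lesssim\|w-\Pi^0w\|_{*,\mathcal NK}.$$
Together with $\|\Pi^0(w-q)\|_{1,L}\lesssim\|w-q\|_{*,L}$, this proves (H1). The forms $c_K$ below are local, so (H3) holds.

*(H4).* For $v=\mathcal R(p,\mu)$ we have
$$\|v-p\|_{1,K}+\|\Pi v-p\|_{1,K}\lesssim\delta(v;K),\qquad j(K)\lesssim\delta(v;\mathcal NK),\qquad \delta(v;K)\lesssim j(\mathcal NK).$$
The first two bounds follow from $p=\Pi^0v$, $\mu=\pi v$ and (3). The third follows from (24). With inverse inequalities, they give (H4).

*(H2).* Integration by parts gives
$$(\nabla(v-p),\nabla q)_K=(\mu-\pi p|_K,\partial_nq)_{\partial K}\qquad(q\in\mathbb P_k). \tag{25}$$

For SIPG, (25) shows that the form equals
$$a(v,v')-(\nabla(v-p),\nabla(v'-p'))+\sum_F\sigma h_F^{-1}([p],[p'])_F .$$
This has the structure required in (H2). Coercivity follows from the assumption and (24).

For HHO, (25) shows that the reconstruction is $\Pi v$. So $c_K$ is the stabilization on $K$ minus $(\nabla(v-\Pi v),\nabla(v'-\Pi v'))_K$, which satisfies the required bound. By (25), the form controls $\|\nabla p\|$. It also controls $\sum_Fh_F^{-1}\|\pi[p]\|_F^2$, and hence the full jumps, by the trace and Poincaré inequalities. Now (24) gives coercivity. ∎
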